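\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{definition}
\newtheorem{df}{Definition}[section]
\newtheorem{rem}[df]{Remark}
\theoremstyle{plain}
\newtheorem{thm}[df]{Theorem}
\newtheorem{pp}[df]{Proposition}
\newtheorem{co}[df]{Corollary}
\newtheorem{lm}[df]{Lemma}
\newtheorem*{mainthm}{Main Theorem}
\newtheorem{cond}{Condition}
\renewcommand{\thecond}{\Alph{cond}}

\newcommand{\A}{\mathcal A}
\newcommand{\fA}{\mathfrak A}
\newcommand{\Hil}{\mathcal H}
\newcommand{\U}{\mathcal U}
\newcommand{\R}{\mathbb R}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\id}{\mathrm{id}}
\numberwithin{equation}{section}

\title{Finiteness of statistics in conformal field theories\\ of dimension at least three}
\author{Claude}
\date{Autonomous unpublished manuscript}

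\begin{document}\sloppy
\maketitle

\begin{abstract}
We prove that infinite statistics does not occur in a conformal field theory on Minkowski space of dimension $d\geq3$ which satisfies Haag duality and whose time evolution is locally generated. Every covariant Doplicher--Haag--Roberts representation with positive energy is a direct sum of irreducible ones with finite statistics, and there are only countably many of the latter. No particle structure, nuclearity, or split property is assumed. The proof uses the positive cone in the Connes fusion of a sector with its mirror image. The corresponding statement for $d=2$ is false.
\end{abstract}

\tableofcontents

\section*{Introduction}

Doplicher, Haag, and Roberts (DHR) showed that an irreducible localized charge in spacetime dimension $d\geq3$ obeys para-Bose or para-Fermi statistics of finite order, or else \emph{infinite statistics} \cite{DHR71}. Their construction of conjugate charges \cite{DHR74} requires finite statistics, and so does the reconstruction of the field algebra and the compact gauge group \cite{DR90}. Whether the infinite case can be excluded has been a basic question of the theory since then.

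For representations with an isolated mass shell, the answer is yes, by the work of Fredenhagen \cite{Fre81} and Buchholz--Fredenhagen \cite{BF82}. Their arguments rest on the isolated mass shell, which a conformal theory never has. On the other hand, sectors with infinite statistics do exist \cite{Fre94}, and in low dimensions they occur in a model as regular as the Virasoro net with $c=1$ \cite{Car03}. For conformal theories in $d\geq3$ we know of no general result in either direction.

In this paper we settle the question for conformal theories with local dynamics. By this we mean that a short time evolution can be cut off in space, giving a local unitary with finite propagation speed. This is the bounded-operator form of the existence of an energy density. It is stated precisely as condition \ref{CondA} in section \ref{sec:cond}.

\begin{mainthm}
Let $\A$ be a Haag dual conformal net on Minkowski space of dimension $d\geq3$ which satisfies condition \ref{CondA}. Then every covariant DHR representation of $\A$ with positive energy is a direct sum of irreducible representations with finite statistics. Up to equivalence, there are at most countably many such irreducible representations.
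\end{mainthm}

This is the combination of theorems \ref{main} and \ref{count}. Besides infinite statistics, it excludes continuous families of sectors and factor representations of types II and III within this class. The Virasoro example satisfies all the hypotheses except $d\geq3$. We do not treat nets which are only Poincar\'e covariant, or nets without local dynamics.

\subsubsection*{Positivity and rigidity}

We use the language of Connes fusion, following the work of Gui \cite{Gui19}, which extends that of Wassermann \cite{Was98}. There the transport form on a fusion product is proved to be positive by identifying it with the inner product of Connes fusion,
\begin{align}
\langle A_1\Omega\boxtimes B_1\Omega|A_2\Omega\boxtimes B_2\Omega\rangle=\langle A_2^*A_1B_2^*B_1\Omega|\Omega\rangle,\tag{$*$}\label{fusion}
\end{align}
where the $A$'s and the $B$'s are intertwiners localized in complementary regions. In \cite{Gui19}, rigidity of the tensor category is known beforehand, and is used to prove that the form is non-degenerate. Here rigidity is exactly what has to be proved, since a sector is dualizable if and only if its statistics is finite. We obtain it from the natural positive cone of a local algebra.

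Let $O$ be a double cone, $M=\A(O)$, and let $\rho$ be localized in $O$. We fuse $\rho$ with its mirror image under the modular conjugation $J$ of $M$. By \eqref{fusion}, this fusion product is the standard form of $M$. The diagonal vectors $A\Omega\boxtimes JAJ\Omega$ generate a self-dual cone, in which every normal state of $M$ has a unique square root. So estimates on states of $M$ become estimates on vectors in the fusion product. The proof then has three steps.\\
(a) \emph{An invariant state}. Local dynamics forces a suitable left inverse of $\rho$ to be conformally covariant. This gives a state on $M$, not necessarily normal, which is invariant under a copy of the Lorentz group preserving $O$.\\
(b) \emph{An invariant vector}. Square roots of normal approximations to this state are almost Lorentz invariant vectors in the fusion product. For $d\geq3$, such vectors can exist only if there is a conformally invariant vector.\\
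(c) \emph{Non-degeneracy}. The invariant vector defines a second left inverse, which is locally normal. Its value on a charge transporter is a two-point function with positive energy, and so cannot vanish identically at spacelike distances. This means that the statistics is finite.

Several ingredients are borrowed. The description of conjugate sectors by modular conjugations is due to Guido and Longo \cite{GL92}, and the fusion of a module with its conjugate has recently been used for non-rational chiral nets in \cite{Gui26}. Covariant left inverses of sectors with infinite dimension were studied in \cite{BCL98}. The construction of covariance cocycles from local implementers follows \cite{DFK04}. The passage from an invariant state to almost invariant vectors is the argument of Day and Connes \cite{Con76}, as used for group representations by Bekka \cite{Bek90}. The last part of (b) is the usual proof of relative property (T) \cite{BHV08}.

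\subsubsection*{Outline of this paper}

Chapter 1 fixes the setting and recalls a criterion for finite statistics. Chapters 2, 3, and 4 carry out steps (a), (b), and (c) respectively. In chapter 5 we prove countability and discuss the hypotheses.

\subsubsection*{Conventions and Notations}

Throughout, $d\geq3$. Inner products are linear in the first variable. We write $D_1\Subset D_2$ if $\overline{D_1}\subset D_2$. ``For $g$ near $1$'' means for all $g$ in some neighborhood of the identity. A \emph{ball} is an open ball in the hyperplane $x^0=0$.\\

\noindent
$G$: the universal covering group of the identity component of the conformal group.\\
$\tau(a),\delta_s$: the translation by $a\in\R^d$, and the dilation by $e^s$.\\
$\tau_t$: the time translation by $t$.\\
$O$: the double cone whose base is the unit ball centered at $0$.\\
$\A(B)$: the algebra of the double cone whose base is the ball $B$.\\
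$B^\ell$: the $\ell$-neighborhood of the ball $B$.

\section{Conformal nets and their sectors}

\subsection{Conformal nets}\label{sec:nets}

A \textbf{Haag dual conformal net} $\A$ assigns to each double cone $D\subset\R^d$ a von Neumann algebra $\A(D)$ on a separable Hilbert space $\Hil$, such that the following hold.\\
(a) (Isotony) If $D_1\subset D_2$, then $\A(D_1)\subset\A(D_2)$.\\
(b) (Haag duality) $\A(D)$ is the commutant of the algebras $\A(D_1)$ with $D_1$ spacelike to $D$.\\
(c) (Covariance) There is a strongly continuous unitary representation $U$ of $G$ with the following property. Set $\alpha_g=\Ad U(g)$. For each $D$, if $g$ is near $1$, then $\alpha_g(\A(D_1))=\A(gD_1)$ for all double cones $D_1\subset D$.\\
(d) (Positivity of energy) The translations have spectrum in the closed forward light cone.\\
(e) (Vacuum) The translation invariant vectors are the multiples of a unit vector $\Omega$. It is $G$-invariant, and is cyclic for $\fA=\bigcup_D\A(D)$.

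We set $\omega=\langle\cdot\,\Omega|\Omega\rangle$ and $M=\A(O)$. The following standard properties will be used.\\
(1) $\Omega$ is cyclic and separating for every $\A(D)$, and $\A(D)$ is a type III factor \cite{Dri77,BGL93}. By dilation covariance, $M$ is generated by the algebras $\A(D)$ with $D\Subset O$.\\
(2) Let $J$ be the modular conjugation of $(M,\Omega)$. Then
\begin{align}
JU(g)J=U(rg)\qquad(g\in G),\label{J}
\end{align}
where $r$ is the involutive automorphism of $G$ induced by the conformal reflection in the edge of $O$ \cite{BGL93}. It maps the translations to the special conformal transformations, which form a subgroup conjugate in $G$ to the translation group.\\
(3) $O$ is conformally equivalent to the forward light cone, and to $\R\times\mathbb H^{d-1}$ where $\mathbb H^{d-1}$ is hyperbolic space \cite{HL82}. Let $L\subset G$ be the connected subgroup acting by isometries on the second factor. It is conjugate in $G$ to the Lorentz subgroup. For $l\in L$ we have $lO=O$ and $rl=l$.

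We fix a connected open $r$-invariant neighborhood $\U$ of $1\in G$ such that
\begin{align}
\alpha_g(\A(\tfrac14O))\subset\A(\tfrac12O),\qquad \alpha_g(\A(\tfrac12O))\subset M\qquad(g\in\U).\label{nbhd}
\end{align}
We also fix $0<\eta<\frac14$ so small that the set
\begin{align}
S=\{a\in\R^d:\tau(a)\in\U,\ \eta O+a\text{ is spacelike to }\eta O\}\label{S}
\end{align}
has non-empty interior.

\subsection{Localized endomorphisms}\label{sec:dhr}

We recall some facts from \cite{DHR71}. A unital $*$-endomorphism $\rho$ of $\fA$ is \textbf{localized} in a double cone $O_0$ if it acts trivially on $\A(D)$ for every $D$ spacelike to $O_0$. It is a \textbf{DHR endomorphism} if, moreover, it is unitarily equivalent to an endomorphism localized in any prescribed double cone. A \textbf{DHR representation} is a representation unitarily equivalent to a DHR endomorphism. Such a $\rho$ is normal on each local algebra. By Haag duality, $\rho(\A(D))\subset\A(D)$ when $D\supset O_0$, and $\End(\rho)=\rho(\fA)'$ is contained in $\A(O_0)$.

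\begin{df}\label{cov}
A DHR endomorphism $\rho$ localized in $O_0$ is \textbf{covariant with positive energy}, or simply \textbf{covariant}, if there is a strongly continuous unitary representation $U_\rho$ of $G$ on $\Hil$ which satisfies the spectrum condition and has the following properties. Set
\begin{align*}
\beta_g=\Ad U_\rho(g),\qquad z_g=U_\rho(g)U(g)^*.
\end{align*}
(C1) For each $D$, if $g$ is near $1$, then $\beta_g(\rho(x))=\rho(\alpha_g(x))$ for all $x\in\A(D)$.\\
(C2) For each double cone $O_1\Supset O_0$, if $g$ is near $1$, then $z_g\in\A(O_1)$.\\
(C3) $U_\rho(G)$ commutes with $\End(\rho)$.
\end{df}

(C2) says that covariance is implemented by charge transporters. (C3) is automatic if $\rho$ is irreducible. In general it says that the conformal transformations are observables of the representation (cf.\ \cite{Kos02}), so that $G$ does not act on multiplicity spaces. We have the cocycle identity
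\begin{align}
z_{gh}=z_g\alpha_g(z_h).\label{cocycle}
\end{align}
By iteration, (C1) holds for all $x\in\fA$ when $g$ is any Poincar\'e transformation or dilation.

If $e\in\End(\rho)$ is a non-zero projection, we can choose an isometry $v\in\A(O_0)$ with $vv^*=e$, because $\A(O_0)$ is a type III factor. Then $\rho_e=v^*\rho(\cdot)v$ is a DHR endomorphism localized in $O_0$. If $\rho$ is covariant, then so is $\rho_e$, with representation $v^*U_\rho(g)v$ and cocycle $v^*z_g\alpha_g(v)$.

A \textbf{left inverse} of $\rho$ is a unital completely positive map $\phi:\fA\to B(\Hil)$ satisfying
\begin{align}
\phi(\rho(x)y\rho(x'))=x\phi(y)x'\qquad(x,x',y\in\fA).\label{left}
\end{align}
Left inverses exist: take a pointwise weak limit point of $\Ad T_n$, where the unitaries $T_n$ transport $\rho$ to spacelike infinity. They need not be normal on local algebras. By \eqref{left} and Haag duality,
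\begin{align}
\phi(\A(D))\subset\A(D)\qquad(D\supset O_0).\label{leftloc}
\end{align}

Let $T\in\Hom(\rho,\rho')$ be unitary, where $\rho'$ is localized spacelike to $O_0$. The \textbf{statistics operator} $\varepsilon=T^*\rho(T)$ is independent of these choices. It is a self-adjoint unitary in $\End(\rho^2)$, and
\begin{align}
\varepsilon y\varepsilon=\rho(y)\qquad(y\in\End(\rho)).\label{flip}
\end{align}
If $\rho$ is irreducible, then $\phi(\varepsilon)$ is a scalar independent of $\phi$. We say that $\rho$ has \textbf{finite statistics} if this scalar is non-zero.

\subsection{A criterion for finite statistics}

The following is a form of the argument of \cite{DHR71} for reducible endomorphisms.

\begin{pp}\label{criterion}
Suppose that a DHR endomorphism $\rho$ has a left inverse $\psi$ with $\psi(\varepsilon)\neq0$. Then there is a minimal projection $e\in\End(\rho)$ such that $\rho_e$ has finite statistics.
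\end{pp}

\begin{proof}
By \eqref{left}, $\Lambda=\psi(\varepsilon)$ is a self-adjoint element of $\End(\rho)$, and $\psi$ takes scalar values on $\End(\rho)$. For any projection $e\in\End(\rho)$, equation \eqref{flip} and the Schwarz inequality give
\begin{align*}
\psi(e)=\psi(\varepsilon\rho(e)\varepsilon)\geq\psi(\varepsilon\rho(e))\psi(\rho(e)\varepsilon)=\Lambda e\Lambda.
\end{align*}
Choose $\gamma>0$ such that the spectral projection $p$ of $|\Lambda|$ for $[\gamma,\infty)$ is non-zero. Every non-zero projection $e\leq p$ in $\End(\rho)$ satisfies $\psi(e)\geq\|e\Lambda^2e\|\geq\gamma^2$. Hence $p\End(\rho)p$ is finite dimensional. So it contains a minimal projection $e$ with $\Lambda e=\kappa e$ for some $\kappa\neq0$.

Let $v$ be as above. Then $\psi_e=\psi(v\cdot v^*)/\psi(e)$ is a left inverse of the irreducible endomorphism $\rho_e$. By naturality, the statistics operator of $\rho_e$ is $\varepsilon_e=v^*\rho(v^*)\varepsilon\rho(v)v$. Since $e$ commutes with $\rho(\fA)$, equation \eqref{flip} implies $e\varepsilon e=\rho(e)\varepsilon\rho(e)$. Therefore
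\begin{align*}
\psi(v\varepsilon_ev^*)=\psi(\rho(v^*)e\varepsilon e\rho(v))=v^*e\Lambda ev=\kappa.
\end{align*}
Thus $\psi_e(\varepsilon_e)\neq0$.
\end{proof}

\section{Covariant left inverses}

\subsection{Local dynamics}\label{sec:cond}

From now on, we assume that $\A$ satisfies the following condition.

\begin{cond}\label{CondA}
{~}\\
(a) If the closure of a ball $B$ is covered by balls $b_1,\dots,b_n$, then $\A(B)\subset\A(b_1)\vee\cdots\vee\A(b_n)$.\\
(b) For any ball $B$ and any $\ell>0$, there exist a ball $\widetilde B$ and $t_0>0$ with the following property. For each $|t|<t_0$ there is a unitary $u\in\A(\widetilde B)$ such that
\begin{gather}
uxu^*=\alpha_{\tau_t}(x)\qquad(x\in\A(B)),\label{impl}\\
u^*\A(b)u\subset\A(b^\ell)\qquad\text{for every ball $b$ of radius $\ell$}.\label{speed}
\end{gather}
\end{cond}

One should think of $u$ as the evolution generated by the energy density, multiplied by a cutoff function which equals $1$ near $B$. Then \eqref{speed} expresses finite propagation speed. Only time translations appear in the condition, and no continuity or group law is required of $u$.

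In chapters 2--4, we fix a covariant DHR endomorphism $\rho$. Conjugating $\rho$ by a translation and a dilation preserves covariance and statistics. So we may assume that $\rho$ is localized in $O_0=\eta O$. We let $\mathcal Z$ be the group of unitaries in the center of $\End(\rho)$.

\begin{lm}\label{inner}
There exist a ball $\widetilde B$ and $t_0>0$ with the following property. For each $|t|<t_0$, there are a unitary $u\in\A(\widetilde B)$ and an element $c\in\mathcal Z$ such that
\begin{align}
\alpha_{\tau_t}(x)=uxu^*,\qquad\beta_{\tau_t}(x)=c\rho(u)x\rho(u)^*c^*\qquad(x\in\A(3O)).\label{innereq}
\end{align}
\end{lm}

\begin{proof}
Apply condition \ref{CondA}-(b) to the base $B$ of $3O$, with $\ell=\frac14$. We may assume $t_0<\ell$. Write $\alpha=\alpha_{\tau_t}$. We claim that
\begin{align}
u\rho(u^*xu)u^*=\alpha\rho\alpha^{-1}(x)\qquad(x\in\fA).\label{transport}
\end{align}
Both sides are locally normal homomorphisms. By condition \ref{CondA}-(a), it suffices to consider $x\in\A(b)$, where $b$ has radius $\ell$. Both $u^*xu$ and $\alpha^{-1}(x)$ then belong to $\A(b^\ell)$.

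If $b^\ell$ is disjoint from the base of $O_0$, then $\rho$ acts trivially on $\A(b^\ell)$, and both sides of \eqref{transport} equal $x$. Otherwise $b^\ell\subset B$. In this case \eqref{impl} gives $u^*xu=\alpha^{-1}(x)$. Since $\rho$ preserves $\A(B)$, a second application of \eqref{impl} gives \eqref{transport}.

By \eqref{transport}, the unitary $y=\rho(u)u^*$ belongs to $\Hom(\alpha\rho\alpha^{-1},\rho)$. So does $z_{\tau_t}$, by (C1). Hence $c=z_{\tau_t}y^*\in\End(\rho)$. For any $w\in\End(\rho)\subset\A(B)$, we have $z_{\tau_t}\alpha(w)z_{\tau_t}^*=w$ by (C3), and $y\alpha(w)y^*=\rho(u)w\rho(u)^*=w$. Thus $c\in\mathcal Z$. Finally, $\beta_{\tau_t}=\Ad(cy)\circ\alpha$, which proves \eqref{innereq}.
\end{proof}

\subsection{Covariance of a left inverse}

\begin{pp}\label{covleft}
There is a left inverse $\phi$ of $\rho$ such that, for $g$ near $1$,
\begin{align}
\phi(\beta_g(x))=\alpha_g(\phi(x))\qquad(x\in M).\label{covlefteq}
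\end{align}
\end{pp}

\begin{proof}
If $\phi_0$ is a left inverse and $c\in\mathcal Z$, then $\phi_0\circ\Ad c$ is also a left inverse. Averaging with an invariant mean on the abelian group $\mathcal Z$, we obtain a left inverse $\phi$ satisfying $\phi\circ\Ad c=\phi$ for all $c\in\mathcal Z$.

Let $\widetilde B,t_0$ be as in lemma \ref{inner}. Choose a neighborhood $\mathcal V$ of $1$ such that for every $h\in\mathcal V$, both $\alpha_h^{-1}$ and $\beta_h^{-1}$ map $\A(2O)$ into $\A(3O)$, the algebra $\alpha_h(\A(\widetilde B))$ is contained in $\fA$, and (C1) holds for $h$ on $\A(\widetilde B)$. This is possible by (C2).

Let $g=h\tau_th^{-1}$, where $h\in\mathcal V$ and $|t|<t_0$. With $u,c$ as in lemma \ref{inner}, set $u'=\alpha_h(u)$. Then $\beta_h(\rho(u))=\rho(u')$, and $\beta_h(c)=c$ by (C3). So \eqref{innereq} gives
\begin{align*}
\alpha_g(x)=u'xu'^*,\qquad\beta_g(x)=c\rho(u')x\rho(u')^*c^*\qquad(x\in\A(2O)).
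\end{align*}
By \eqref{left} and \eqref{leftloc}, we conclude that
\begin{align}
\phi(\beta_g(x))=u'\phi(x)u'^*=\alpha_g(\phi(x))\qquad(x\in\A(2O)).\label{onestep}
\end{align}

Let $X$ be the generator of $\tau_t$ in the Lie algebra of $G$. The span of $\{\Ad(h)X:h\in\mathcal V\}$ is $\Ad(G)$-invariant by analyticity, and $\mathfrak{so}(d,2)$ is simple. So there exist $h_1,\dots,h_n\in\mathcal V$ such that the vectors $\Ad(h_j)X$ form a basis. By the inverse function theorem, every $g$ near $1$ is a product $g_1\cdots g_n$, where $g_j=h_j\tau_{t_j}h_j^{-1}$ and the $t_j$ are small. For $g$ sufficiently near $1$, all the automorphisms $\beta_{g_j\cdots g_n}$ map $M$ into $\A(2O)$. Applying \eqref{onestep} $n$ times proves \eqref{covlefteq}.
\end{proof}

\section{The fusion of a sector with its mirror image}

\subsection{The conformal action on the fusion product}

By Haag duality, the bounded operators which intertwine the vacuum representation and $\rho$ in the spacelike complement of $O$ are exactly the elements $A\in M$. Their mirror images are the elements $B\in JMJ=M'$. Formula \eqref{fusion} therefore identifies the Connes fusion of $\rho$ and its mirror image with $\Hil$, via $A\Omega\boxtimes B\Omega\mapsto AB\Omega$. In this realization, $x\in M$ acts as $\rho(x)$, and $JxJ$ acts as $J\rho(x)J$.

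The closure $\mathcal P$ of the set of diagonal vectors $AJAJ\Omega$, $A\in M$, is the natural positive cone of $M$. We will use the following facts \cite{Ara74,Haa75}. Every normal state of $M$ is represented by a unique vector in $\mathcal P$. For $\xi_1,\xi_2\in\mathcal P$, the corresponding functionals on $M$ satisfy
\begin{align}
\|\xi_1-\xi_2\|^2\leq\|\omega_{\xi_1}-\omega_{\xi_2}\|.\label{PS}
\end{align}
The cone is preserved by $wJwJ$ for each $w\in M$, and by each unitary which normalizes $M$ and fixes $\Omega$.

\begin{lm}\label{W}
For $g\in\U$ we have $z_g\in\A(\frac12O)$. There is a strongly continuous unitary representation $W$ of $G$ on $\Hil$ such that
\begin{align}
W(g)=z_g\cdot Jz_{rg}J\cdot U(g)\qquad(g\in\U).\label{Wdef}
\end{align}
If $g\in\U$, $y\in M$, and $\beta_g(y)\in M$, then
\begin{align}
W(g)yW(g)^*=\beta_g(y).\label{Wbeta}
\end{align}
\end{lm}

\begin{proof}
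Since $\U$ is open and connected, any $g\in\U$ is a product $k_1\cdots k_m$ whose partial products lie in $\U$, and whose factors are so near $1$ that $z_{k_j}\in\A(\frac14O)$. Then $z_g\in\A(\frac12O)$ by \eqref{cocycle} and \eqref{nbhd}.

Set $\overline z_g=Jz_{rg}J$, which belongs to $M'$ for $g\in\U$. By \eqref{J} and \eqref{cocycle}, we have $\overline z_{gh}=\overline z_g\alpha_g(\overline z_h)$. Suppose that $g,h,gh\in\U$. By \eqref{nbhd}, $\alpha_g(z_h)$ belongs to $M$, and hence commutes with $\overline z_g$. So
\begin{align*}
z_g\overline z_gU(g)\cdot z_h\overline z_hU(h)=z_g\alpha_g(z_h)\cdot\overline z_g\alpha_g(\overline z_h)\cdot U(gh)=z_{gh}\overline z_{gh}U(gh).
\end{align*}
Thus \eqref{Wdef} is a strongly continuous local representation on $\U$. As $\U$ is connected and $G$ is simply connected, it extends to $G$. Equation \eqref{Wbeta} follows from $W(g)=\overline z_gU_\rho(g)$.
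\end{proof}

\begin{lm}\label{WL}
For every $l\in L$, the unitary $W(l)$ normalizes $M$, preserves $\mathcal P$, and commutes with $J$. Moreover,
\begin{align}
W(l)\rho(x)W(l)^*=\rho(\alpha_l(x))\qquad(x\in M).\label{WLeq}
\end{align}
\end{lm}

\begin{proof}
Since $L$ is connected, it suffices to consider $l$ near $1$. Then $W(l)=z_lJz_lJU(l)$, where $z_l\in M$, and where $U(l)$ normalizes $M$ and fixes $\Omega$. This proves the first sentence. Equation \eqref{WLeq} follows from (C1) and \eqref{Wbeta}.
\end{proof}

\subsection{Existence of an invariant vector}

The next lemma is the step that cannot be carried out when $d=2$.

\begin{lm}\label{T}
Let $V$ be a strongly continuous unitary representation of a connected covering group of the Poincar\'e group of $\R^d$, $d\geq3$. Suppose that there is a net of unit vectors $\xi_i$ such that $\|V(l)\xi_i-\xi_i\|\to0$ for every $l$ in the Lorentz subgroup. Then $V$ has a non-zero translation invariant vector.
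\end{lm}

\begin{proof}
Suppose not, and let $E$ be the spectral measure of the translations. Then $\langle E(\cdot)\xi_i|\xi_i\rangle$ is a probability measure on $\R^d\setminus\{0\}$. Let $m_i$ be its image on the projective space $\R P^{d-1}$. For each Lorentz transformation $l$, the total variation of $l_*m_i-m_i$ is at most $2\|V(l)\xi_i-\xi_i\|$. So any weak limit point $m$ of the $m_i$ is a Lorentz invariant probability measure.

Consider the boosts in the direction of the $j$-th spatial basis vector $e_j$. Under these, every point of $\R P^{d-1}$ converges to a point of the fixed set
\begin{align*}
F_j=\{[1:\pm e_j]\}\cup\{[p]:p_0=p_j=0\}.
\end{align*}
By invariance and dominated convergence, $m(F_j)=1$. But $F_1\cap\cdots\cap F_{d-1}$ is empty when $d\geq3$. This is a contradiction.
\end{proof}

\begin{pp}\label{invvec}
The representation $W$ has a $G$-invariant unit vector $\Theta$.
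\end{pp}

\begin{proof}
Step 1. Let $\phi$ be as in proposition \ref{covleft}, and let $\theta$ be the state $\omega\circ\phi$ on $M$. For $l\in L$, let $\widetilde\beta_l$ be the restriction of $\Ad W(l)$ to $M$. By \eqref{Wbeta} and \eqref{covlefteq}, we have $\theta\circ\widetilde\beta_l=\theta$ for $l$ near $1$, and hence for all $l\in L$.\\

Step 2. Fix $l_1,\dots,l_n\in L$. The normal states of $M$ are weak$^*$ dense in the state space. So by step 1, the convex set
\begin{align*}
\{(\theta'\circ\widetilde\beta_{l_j}-\theta')_{1\leq j\leq n}:\theta'\text{ is a normal state of }M\}\subset(M_*)^n
\end{align*}
has $0$ in its weak closure. By the Hahn--Banach theorem, $0$ is in its norm closure. Let $\xi\in\mathcal P$ represent a normal state $\theta'$. By lemma \ref{WL}, $W(l_j)^*\xi$ belongs to $\mathcal P$ and represents $\theta'\circ\widetilde\beta_{l_j}$. Hence \eqref{PS} gives
\begin{align*}
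\|W(l_j)\xi-\xi\|^2\leq\|\theta'\circ\widetilde\beta_{l_j}-\theta'\|.
\end{align*}
We conclude that there is a net of unit vectors $\xi_i$ with $\|W(l)\xi_i-\xi_i\|\to0$ for every $l\in L$.\\

Step 3. Since $L$ is conjugate to the Lorentz subgroup of $G$, lemma \ref{T} shows that $W$ has a unit vector $\Theta$ invariant under the translations. Now recall Mautner's phenomenon \cite{Moo80}: in a unitary representation of a connected Lie group with simple Lie algebra, a vector fixed by a non-trivial $\Ad$-unipotent one-parameter subgroup is fixed by the whole group. Thus $\Theta$ is $G$-invariant.
\end{proof}

\section{Finiteness of statistics}

\subsection{The left inverse associated to an invariant vector}

\begin{pp}\label{normalleft}
Let $\Theta$ be a $W$-invariant unit vector. Then $\rho$ has a left inverse $\psi$ such that
\begin{align}
\omega(\psi(y))=\langle y\Theta|\Theta\rangle\qquad(y\in M).\label{psistate}
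\end{align}
\end{pp}

\begin{proof}
Step 1. Let $M_0=\bigcup_{D\Subset O}\A(D)$, which is a strongly dense $*$-subalgebra of $M$. We show that
\begin{align}
\langle\rho(x)J\rho(y)J\Theta|\Theta\rangle=\omega(xJyJ)\qquad(x,y\in M_0).\label{vac}
\end{align}
Choose $D\Subset O$ with $x,y\in\A(D)$. Let $l_n\in L$ be translations along a geodesic of $\mathbb H^{d-1}$ whose lengths tend to infinity. For any $D_1\Subset O$, the region $l_nD$ is spacelike to $D_1$ for all large $n$. Set $X_n=\alpha_{l_n}(x)J\alpha_{l_n}(y)J$. Taking $D_1=O_0$, we see from lemma \ref{WL} that the left hand side of \eqref{vac} equals $\langle X_n\Theta|\Theta\rangle$ for large $n$.

Every weak limit point of the bounded sequence $X_n$ commutes with $M_0$ and with $JM_0J$. It is therefore a scalar, since $M$ is a factor. As $\omega(X_n)=\omega(xJyJ)$ for all $n$, this scalar is $\omega(xJyJ)$. This proves \eqref{vac}.\\

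Step 2. By \eqref{vac}, the formula $R(xJyJ\Omega)=\rho(x)J\rho(y)J\Theta$, $x,y\in M_0$, extends linearly to an isometry $R$ of $\Hil$. By the normality of $\rho$ on $M$,
\begin{align}
R\Omega=\Theta,\qquad Rx=\rho(x)R,\qquad RJxJ=J\rho(x)JR\qquad(x\in M).\label{R}
\end{align}
Define $\psi_0(y)=R^*yR$ for $y\in M$. Since $y$ commutes with $J\rho(M)J$, the operator $\psi_0(y)$ commutes with $JMJ$, and so belongs to $M$. The map $\psi_0$ is unital and completely positive. By \eqref{R}, it satisfies \eqref{psistate}, and it satisfies \eqref{left} for $x,x',y\in M$.

For $x\in\A(\frac12O)$ and $g$ near $1$, (C1) and \eqref{Wbeta} give
\begin{align*}
RU(g)x\Omega=\rho(\alpha_g(x))\Theta=W(g)\rho(x)\Theta=W(g)Rx\Omega.
\end{align*}
Since $\A(\frac12O)\Omega$ is dense, we have $RU(g)=W(g)R$.\\

Step 3. We extend $\psi_0$ to $\fA$ using dilations. By \eqref{cocycle}, we have $z_{\delta_s}\in M$ for all $s\leq0$. Hence $\beta_{\delta_s}$ maps $\A(e^{-s}O)$ into $M$, and in particular maps $M$ into $M$. For $s\leq0$ near $0$, equation \eqref{Wbeta} and step 2 imply
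\begin{align}
\psi_0(\beta_{\delta_s}(y))=R^*W(\delta_s)yW(\delta_s)^*R=\alpha_{\delta_s}(\psi_0(y))\qquad(y\in M).\label{dil}
\end{align}
By iteration, the two ends of \eqref{dil} are equal for all $s\leq0$. Therefore the formulas
\begin{align*}
\psi(y)=\alpha_{\delta_t}\psi_0\beta_{\delta_{-t}}(y)\qquad(t\geq0,\ y\in\A(e^tO))
\end{align*}
are compatible, and define a unital completely positive map on $\fA$ extending $\psi_0$. Since $\beta_{\delta_{-t}}\rho=\rho\alpha_{\delta_{-t}}$, it satisfies \eqref{left}.
\end{proof}

\subsection{Non-vanishing of the statistics parameter}

\begin{pp}\label{nonzero}
The left inverse $\psi$ of proposition \ref{normalleft} satisfies $\psi(\varepsilon)\neq0$.
\end{pp}

\begin{proof}
Define
\begin{align*}
F(a)=\langle U_\rho(r\tau(a))J\Theta|J\Theta\rangle\qquad(a\in\R^d).
\end{align*}
The subgroup $r\tau(\R^d)$ is conjugate in $G$ to the translation group, and $U_\rho$ has positive energy. So $F$ is the Fourier transform of a probability measure supported in a closed convex cone containing no line. It is therefore the continuous boundary value of a holomorphic function on a tube domain. Since $F(0)=1$, the edge-of-the-wedge theorem shows that $F$ cannot vanish on a non-empty open set. In particular, we can choose $a$ in the set $S$ of \eqref{S} such that $F(a)\neq0$.

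Write $g=\tau(a)\in\U$. By \eqref{Wdef} and \eqref{J}, we have $W(g)=z_gJU_\rho(rg)J$. The invariance of $\Theta$ thus gives $z_g^*\Theta=JU_\rho(rg)J\Theta$. Since $z_g\in M$, equation \eqref{psistate} yields
\begin{align*}
\omega(\psi(z_g))=\langle\Theta|z_g^*\Theta\rangle=\langle\Theta|JU_\rho(rg)J\Theta\rangle=F(a)\neq0.
\end{align*}
On the other hand, $z_g^*$ intertwines $\rho$ with $\alpha_g\rho\alpha_g^{-1}$, which is localized in $O_0+a$, spacelike to $O_0$. So $\varepsilon=z_g\rho(z_g^*)$, and $\psi(\varepsilon)=\psi(z_g)z_g^*\neq0$.
\end{proof}

\begin{thm}\label{main}
Let $\A$ be a Haag dual conformal net in dimension $d\geq3$ satisfying condition \ref{CondA}. Then every covariant DHR endomorphism with positive energy is a direct sum of irreducible ones with finite statistics. In particular, an irreducible one has finite statistics.
\end{thm}

\begin{proof}
By propositions \ref{invvec}, \ref{normalleft}, \ref{nonzero}, and \ref{criterion}, every covariant DHR endomorphism has an irreducible subrepresentation with finite statistics. Given $\rho$, choose a maximal family of mutually orthogonal minimal projections $e_j\in\End(\rho)$ such that each $\rho_{e_j}$ has finite statistics. Suppose that $e=1-\sum_je_j$ is non-zero. Then $\rho_e$ is covariant by section \ref{sec:dhr}, and so it contains an irreducible subrepresentation with finite statistics. This contradicts maximality. Hence $\sum_je_j=1$.
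\end{proof}

\section{Epilogue}

\subsection{The number of sectors and the gauge group}

Lemma \ref{T} also controls the number of sectors. This argument does not use condition \ref{CondA}. We use the following facts from \cite{DHR74}. An irreducible Poincar\'e covariant DHR endomorphism $\rho$ with finite statistics has a Poincar\'e covariant conjugate $\overline\rho$. If $\sigma$ is another such endomorphism, then $\dim\Hom(\id,\sigma\overline\rho)$ is $1$ when $\sigma\simeq\rho$, and is $0$ otherwise.

\begin{thm}\label{count}
There are at most countably many equivalence classes of irreducible Poincar\'e covariant DHR endomorphisms with finite statistics.
\end{thm}

\begin{proof}
Suppose that $\{\rho_i\}$ is an uncountable family of mutually inequivalent ones. We may localize all $\rho_i$ in one double cone, and all $\overline{\rho_i}$ in a second double cone whose closure is spacelike to that of the first. Let $z^i,\overline z^i$ be their covariance cocycles. The endomorphism $\rho_i\overline{\rho_j}$ is covariant under
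\begin{align*}
U_{ij}(g)=\rho_i(\overline z^j_g)z^i_gU(g).
\end{align*}
By Haag duality, there is a compact neighborhood $\mathcal K$ of $1$ in the covering Poincar\'e group, independent of $i,j$, on which $\overline z^j_g$ is fixed by $\rho_i$ and commutes with $z^i_g$. Hence $U_{ij}(g)=z^i_g(z^j_g)^*U_{jj}(g)$ for $g\in\mathcal K$.

The continuous maps from $\mathcal K$ to the unitary group of $\Hil$, with its strong topology, form a separable metrizable space. So there exist an index $j$ and indices $i_n\neq j$ such that $z^{i_n}_g\to z^j_g$ strongly for every $g\in\mathcal K$.

Let $R_j\in\Hom(\id,\rho_j\overline{\rho_j})$ be an isometry. Then $U_{jj}(g)R_jU(g)^*$ is a scalar multiple of $R_j$. These scalars form a character of the covering Poincar\'e group, which must be trivial. So $\xi=R_j\Omega$ is $U_{jj}$-invariant. It follows that $U_{i_nj}(g)\xi\to\xi$ for $g\in\mathcal K$, and hence for all $g$. Applying lemma \ref{T} to $\bigoplus_nU_{i_nj}$, we find a translation invariant unit vector $\zeta$ for some $U_{i_nj}$.

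Set $\sigma=\rho_{i_n}\overline{\rho_j}$. For $x\in\fA$ and large spatial $a$, we have $\langle\sigma(x)\zeta|\zeta\rangle=\langle\alpha_{\tau(a)}(x)\zeta|\zeta\rangle$. By the cluster property, this tends to $\omega(x)$. So $\sigma$ contains the vacuum representation. Thus $\rho_{i_n}\simeq\rho_j$, which is a contradiction.
\end{proof}

The Doplicher--Roberts theorem \cite{DR90} associates to the Poincar\'e covariant sectors with finite statistics a field algebra and a compact gauge group $K$. These sectors correspond bijectively to the irreducible representations of $K$, and each occurs in the Hilbert space of the field algebra with finite non-zero multiplicity. Theorems \ref{main} and \ref{count} therefore give the following.

\begin{co}
Under the hypotheses of theorem \ref{main}, the gauge group $K$ is metrizable, and the Hilbert space of the field algebra is separable. Every covariant DHR representation with positive energy is a direct sum of irreducible representations occurring in this Hilbert space.
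\end{co}

\subsection{Remarks on the hypotheses}

The following remarks are not used in the proofs.

\subsubsection*{The case $d=2$}

Consider the product of two Virasoro nets with $c=1$. It satisfies Haag duality on two-dimensional Minkowski space, because the chiral net is strongly additive. It satisfies condition \ref{CondA}, with $u$ given by compactly supported diffeomorphisms of the two light rays. By \cite{Car03}, its irreducible positive energy sectors with a lowest weight outside $\{n^2/4:n\in\mathbb Z\}$ have infinite statistical dimension. So the restriction $d\geq3$ cannot be removed. For $d=2$ the Lorentz group is abelian, and lemma \ref{T} is false.

\subsubsection*{Condition \ref{CondA}}

Consider the metric $-(1+\lambda(x^0)f(\mathbf x))^2(dx^0)^2+d\mathbf x^2$. Here $f$ has compact support and equals $1$ on a large ball, and $\lambda$ is small, is supported in a short time interval, and has integral $t$. In a locally covariant theory with the time-slice property, the relative Cauchy evolution \cite{BFV03} of this metric acts as a time translation inside the ball, acts trivially far away, and has finite propagation speed. Condition \ref{CondA}-(b) then amounts to the unitary implementability of this automorphism, the implementer being local by Haag duality. For free fields this is the existence of the $S$-matrix for a compactly supported perturbation of the metric; see \cite{Wal79}.

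The split property provides unitaries satisfying \eqref{impl} \cite{BDL86}, but it is not known to provide \eqref{speed}. Condition \ref{CondA} enters our proof only through lemma \ref{inner}. We do not know whether it can be replaced by the split property, or whether theorem \ref{main} extends to nets without conformal symmetry.

\begin{thebibliography}{DHR74}
\small

\bibitem[Ara74]{Ara74} H. Araki, Some properties of modular conjugation operator of von Neumann algebras and a non-commutative Radon--Nikodym theorem with a chain rule, \emph{Pacific J. Math.} 50 (1974), 309--354.

\bibitem[BCL98]{BCL98} P. Bertozzini, R. Conti, R. Longo, Covariant sectors with infinite dimension and positivity of the energy, \emph{Comm. Math. Phys.} 193 (1998), 471--492.

\bibitem[BDL86]{BDL86} D. Buchholz, S. Doplicher, R. Longo, On Noether's theorem in quantum field theory, \emph{Ann. Physics} 170 (1986), 1--17.

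\bibitem[Bek90]{Bek90} M. E. B. Bekka, Amenable unitary representations of locally compact groups, \emph{Invent. Math.} 100 (1990), 383--401.

\bibitem[BF82]{BF82} D. Buchholz, K. Fredenhagen, Locality and the structure of particle states, \emph{Comm. Math. Phys.} 84 (1982), 1--54.

\bibitem[BFV03]{BFV03} R. Brunetti, K. Fredenhagen, R. Verch, The generally covariant locality principle, \emph{Comm. Math. Phys.} 237 (2003), 31--68.

\bibitem[BGL93]{BGL93} R. Brunetti, D. Guido, R. Longo, Modular structure and duality in conformal quantum field theory, \emph{Comm. Math. Phys.} 156 (1993), 201--219.

\bibitem[BHV08]{BHV08} B. Bekka, P. de la Harpe, A. Valette, \emph{Kazhdan's Property (T)}, Cambridge University Press, 2008.

\bibitem[Car03]{Car03} S. Carpi, The Virasoro algebra and sectors with infinite statistical dimension, \emph{Ann. Henri Poincar\'e} 4 (2003), 601--611.

\bibitem[Con76]{Con76} A. Connes, Classification of injective factors, \emph{Ann. of Math.} 104 (1976), 73--115.

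\bibitem[DFK04]{DFK04} C. D'Antoni, K. Fredenhagen, S. K\"oster, Implementation of conformal covariance by diffeomorphism symmetry, \emph{Lett. Math. Phys.} 67 (2004), 239--247.

\bibitem[DHR71]{DHR71} S. Doplicher, R. Haag, J. E. Roberts, Local observables and particle statistics I, \emph{Comm. Math. Phys.} 23 (1971), 199--230.

\bibitem[DHR74]{DHR74} S. Doplicher, R. Haag, J. E. Roberts, Local observables and particle statistics II, \emph{Comm. Math. Phys.} 35 (1974), 49--85.

\bibitem[DR90]{DR90} S. Doplicher, J. E. Roberts, Why there is a field algebra with a compact gauge group describing the superselection structure in particle physics, \emph{Comm. Math. Phys.} 131 (1990), 51--107.

\bibitem[Dri77]{Dri77} W. Driessler, On the type of local algebras in quantum field theory, \emph{Comm. Math. Phys.} 53 (1977), 295--297.

\bibitem[Fre81]{Fre81} K. Fredenhagen, On the existence of antiparticles, \emph{Comm. Math. Phys.} 79 (1981), 141--151.

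\bibitem[Fre94]{Fre94} K. Fredenhagen, Superselection sectors with infinite statistical dimension, in \emph{Subfactors (Kyuzeso, 1993)}, World Scientific, 1994, 242--258.

\bibitem[GL92]{GL92} D. Guido, R. Longo, Relativistic invariance and charge conjugation in quantum field theory, \emph{Comm. Math. Phys.} 148 (1992), 521--551.

\bibitem[Gui19]{Gui19} B. Gui, Unitarity of the modular tensor categories associated to unitary vertex operator algebras, II, \emph{Comm. Math. Phys.} 372 (2019), 893--950.

\bibitem[Gui26]{Gui26} B. Gui, Minkowskian open/closed conformal field theory possibly without vacuum: the Cardy case, arXiv:2606.30928.

\bibitem[Haa75]{Haa75} U. Haagerup, The standard form of von Neumann algebras, \emph{Math. Scand.} 37 (1975), 271--283.

\bibitem[HL82]{HL82} P. D. Hislop, R. Longo, Modular structure of the local algebras associated with the free massless scalar field theory, \emph{Comm. Math. Phys.} 84 (1982), 71--85.

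\bibitem[K\"os02]{Kos02} S. K\"oster, Conformal transformations as observables, \emph{Lett. Math. Phys.} 61 (2002), 187--198.

\bibitem[Moo80]{Moo80} C. C. Moore, The Mautner phenomenon for general unitary representations, \emph{Pacific J. Math.} 86 (1980), 155--169.

\bibitem[Wal79]{Wal79} R. M. Wald, Existence of the $S$-matrix in quantum field theory in curved space-time, \emph{Ann. Physics} 118 (1979), 490--510.

\bibitem[Was98]{Was98} A. Wassermann, Operator algebras and conformal field theory III, \emph{Invent. Math.} 133 (1998), 467--538.

\end{thebibliography}

\end{document}
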